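\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sz}{\mathrm{Sz}}
\newcommand{\Rad}{\mathrm{Rad}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\title{Orders of black box groups in quantum polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
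We prove that the order of an arbitrary finite black box group can be computed, and membership in it decided, in quantum polynomial time. The main step is classical. Using number theory oracles, we solve constructive membership in polynomial time for black box simple groups of Lie type in characteristic $2$ other than ${}^2F_4(q)$, including the Suzuki and triality groups. With an order oracle as well, this settles the $p$-core problem of Babai, Beals and Shalev in characteristic $2$.
\end{abstract}

\maketitle

\section{Introduction}

Estimates for the proportion $p_r(S)$ of $r$-regular elements in a finite simple group $S$ are wanted chiefly for algorithms. For classical groups of dimension $d$, Babai, P\'alfy and Saxl \cite{BPS} prove $p_r(S)\ge 1/2d$, and Babai, Guest, Praeger and Wilson \cite{BGPW} find the best bounds that are independent of the field. Such bounds let one remove a simple factor from a group by taking powers of random elements. They underlie the algorithms of Babai, Beals and Seress \cite{BBS} for order and membership in matrix groups of odd characteristic. Holt, Leedham-Green and O'Brien \cite{HLO} treat all characteristics, but exclude composition factors of Suzuki or Ree type and ${}^3D_4(2^n)$. Both papers use oracles for factoring and discrete logarithms.

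For black box groups the obstacle is that regular elements are too plentiful. In a group of Lie type over $\F_q$ of characteristic $p$, the proportion of $p$-singular elements is $O(1/q)$ \cite{GL}. Random sampling therefore may fail to detect a normal $p$-subgroup. This is the \emph{$p$-core problem} of \cite{BB,BSh}. For odd $p$ it was solved by Parker and Wilson \cite{PW}, and for classical groups also by Yal\c{c}{\i}nkaya \cite{Y}, by means of involutions. For $p=2$ the involutions are themselves the missing elements.

Quantum algorithms have stopped short of these groups too. Watrous \cite{W2} computes the order of a solvable black box group. Ivanyos, Magniez and Santha \cite{IMS} allow composition factors of small permutation degree. For arbitrary groups, Le Gall, Nishimura and Thakkar \cite{LNT} show that the order can be verified with the help of a classical witness. We remove both the restriction and the witness.

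\begin{thm}\label{t:quantum}
There is a bounded-error quantum algorithm that, given generators for a subgroup $G$ of a finite black box group with unique encoding, computes $|G|$ in polynomial time. In particular, membership in $G$ can be decided in quantum polynomial time.
\end{thm}

Behind this lies a classical result. Write $\Rad(G)$ for the solvable radical of $G$. By the \emph{number theory oracles} we mean oracles for factoring integers and for discrete logarithms in explicitly given finite fields of characteristic $2$.

\begin{thm}\label{t:radical}
There is a Monte Carlo polynomial-time algorithm that, given a black box group $G$, an order oracle and the number theory oracles,

{\rm (a)} finds a nontrivial element of $\Rad(G)$ whenever there is one; and

{\rm (b)} computes $|G/\Rad(G)|$.
\end{thm}

Most of our work goes into the next theorem. The \emph{constructive membership problem} is to write a given element of a group as a straight-line program in the given generators.

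\begin{thm}\label{t:main}
Let $S$ be a black box group isomorphic to a known simple group of Lie type over $\F_q$, where $q$ is even, and not of type ${}^2F_4$. With the number theory oracles, the constructive membership problem in $S$ can be solved in Las Vegas polynomial time.
\end{thm}

\begin{table}[ht]
\begin{center}
\begin{tabular}{lll}\hline
$S$ & Earlier black box algorithms & Sections\\ \hline
$\SL_2(q)$ & polynomial \cite{KK} & --\\
other classical groups & polynomial with oracles, e.g.\ \cite{BK} & \ref{s:rest}\\
$\Sz(q)$ & a factor $q$ in the time \cite{BrB} & \ref{s:suzuki}\\
${}^3D_4(q)$, $G_2(q)$ & a factor $q$ in the time \cite{KM} & \ref{s:triality}, \ref{s:rest}\\
$F_4(q)$, $E_6^\pm(q)$, $E_7(q)$, $E_8(q)$ & a factor $q$ in the time \cite{KM} & \ref{s:rest}\\ \hline
\end{tabular}
\vspace*{0.15cm}
\caption{The cases of Theorem \ref{t:main}}
\end{center}
\end{table}

\begin{remark}\label{r:main}
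(a) For exceptional $S$ we use only discrete logarithms in fields of characteristic $2$. These can be computed in expected quasi-polynomial time \cite{KW}, which gives a classical quasi-polynomial algorithm with no oracles. The algorithm of Liebeck and O'Brien \cite{LO2} for exceptional groups needs a matrix representation, and it is not polynomial for ${}^3D_4(2^n)$.

(b) We start from the formula of Kantor and Kassabov \cite{KK}. For conjugate elements $u,v$ of odd order in $\SL_2(2^n)$, the \emph{midpoint} $m=\sqrt{uv^{-1}}\,v$ is usually an involution. In $\Sz(q)$ and ${}^3D_4(q)$ it usually has odd order. However, the type of the torus containing $m$ is a computable bit, equal to the absolute trace of a rational function. We exhibit two-parameter families of midpoints in which the poles of this function in one parameter do not depend on the other. The table of bits then has small rank, and linear algebra recovers eigenvalues from it. This last step is in the spirit of algebraic attacks on stream ciphers \cite{CM}.

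(c) Our results depend on the classification of finite simple groups. The degrees of our polynomials are very large, and we make no attempt to reduce them.
\end{remark}

Section \ref{s:prelim} collects the tools. Theorem \ref{t:main} is proved in Sections \ref{s:suzuki}, \ref{s:triality} and \ref{s:rest}, and Theorems \ref{t:radical} and \ref{t:quantum} in Section \ref{s:general}. Section \ref{s:open} returns to some open questions.

\section{Preliminaries}\label{s:prelim}

Elements of a black box group \cite{BSz} are encoded by strings of length $N$, so $|G|\le 2^N$. Classical algorithms see these strings only through oracles for multiplication, inversion and testing for the identity, and the encoding need not be unique. In Monte Carlo polynomial time one can construct nearly uniform random elements together with straight-line programs \cite{Ba}, and also normal closures and derived series \cite{BCFLS}. We treat random elements as uniform, and use them to keep generating sets of size $O(N)$.

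To \emph{guess} an item from a list of polynomial length is to choose it at random. A straight-line program can be checked by evaluating it. So for Theorem \ref{t:main} it is enough to succeed with probability $N^{-O(1)}$, and we may make a bounded number of guesses. \emph{Bounded} always means bounded by an absolute constant.

We use the following known results. Here $S$ is a nonabelian simple group with $|S|\le2^N$.

\begin{lemma}\label{l:known}
{\rm (i) \cite{BPS,BGPW,IKS}} We have $p_r(S)\ge N^{-O(1)}$ for every prime $r$. If $r$ divides $|S|$, and is not the characteristic when $S$ is of Lie type, then also $1-p_r(S)\ge N^{-O(1)}$.

{\rm (ii) \cite{BLNPS,LO1,BKPS}} With an order oracle, a black box copy of $S$ can be named in Monte Carlo polynomial time, up to the distinction between $\Omega_{2l+1}(q)$ and $\mathrm{PSp}_{2l}(q)$. In particular $|S|$ can be found.

{\rm (iii) \cite{BLNPS,KS}} Constructive membership in a black box copy of $S$ takes randomized polynomial time if $S$ is alternating, and time polynomial in $N$ and $q$ if $S$ is classical over $\F_q$. By enumeration, the latter also holds for exceptional and sporadic groups.

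{\rm (iv) \cite{KK}} For a black box group isomorphic to $\SL_2(2^n)$, an isomorphism with $\SL_2(2^n)$ can be constructed and evaluated in both directions in polynomial time, and constructive membership takes polynomial time.

{\rm (v) \cite{HLO}} With the number theory oracles, constructive membership takes Las Vegas polynomial time in subgroups of $\GL_d(2^n)$ with no composition factor of type ${}^2B_2$, ${}^2G_2$, ${}^2F_4$ or ${}^3D_4(2^k)$.

{\rm (vi) \cite{PW}} Let $p$ be an odd prime. Simplicity of a black box group known to be isomorphic to a subgroup of $\GL_d(p)$ can be decided in Monte Carlo time polynomial in $N$ and $d\log p$.

{\rm (vii) \cite[Theorem 1.3]{GT}} Every element of a simple group ${}^2F_4(q)$ fixes a nonzero vector in every nonzero finite module of characteristic $2$.
\end{lemma}

Until the end of Section \ref{s:rest} the characteristic is $2$, we write $q=2^n$, and $\Tr$ is the trace from $\F_q$ to $\F_2$. By (iii) we may assume that $q$ exceeds any fixed power of $N$. An element of odd order has a unique square root among its powers, and this is computed from the odd part of $|S|$.

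Let $\bG$ be a simply connected simple algebraic group of rank at most $8$. Let $F$ be a Steinberg endomorphism such that $\bG^F$ is defined over $\F_q$ and is not of type ${}^2F_4$. The Suzuki case of the next lemma is a twisted Schwartz--Zippel estimate; compare \cite{BGT}.

\begin{lemma}\label{l:count}
Let $Y$ be a closed subset of a bounded power of $\bG$, of dimension $d$ and defined by equations of bounded degree. Then $Y$ contains $O(q^d)$ fixed points of $F$. If $\bG^F=\Sz(q)$, it contains $O(q^{\lfloor d/2\rfloor})$, and $d$ is even if $Y$ is irreducible and $F$-stable. In particular, a proper closed subset of $\bG$ of bounded degree contains a proportion $O(1/q)$ of $\bG^F$.
\end{lemma}

\begin{proof}
The first bound is standard. In the Suzuki case $n$ is odd and $F^2$ is the $q$-power Frobenius map. Suppose that $Y$ is irreducible. If $F(Y)=Y$, then $F^2$ has degree $q^d$ on $Y$, so $q^d$ is a square and $d$ is even.

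Now use induction on $d$. The map $F$ is a fixed isogeny composed with a field automorphism, so $F(Y)$ has bounded degree. If $d$ is odd, the fixed points lie in $Y\cap F(Y)$, which has smaller dimension. If $d>0$ is even, slice $Y$ by the $q$ possible values of a nonconstant matrix entry.
\end{proof}

\begin{lemma}\label{l:product}
Let $\bX$ be an $F$-stable long root subgroup of $\bG$, or an $F$-stable maximal torus if $\bG^F=\Sz(q)$. Put $l=\dim\bG/\dim\bX$, and let $\rho$ be a nontrivial representation of $\bG$ by polynomials of bounded degree. Choose $a_1,\dots,a_l,g\in\bG^F$ at random. With probability bounded away from $0$, the equation
\begin{equation}\label{e:product}
\rho(x_1^{a_1})\cdots\rho(x_l^{a_l})=\rho(g)
\end{equation}
has finitely many solutions in $\bX^l$, and at least one in $(\bX^F)^l$.
\end{lemma}

\begin{proof}
Let $Y_j$ be the closure of $\bX^{a_1}\cdots\bX^{a_j}$. It is irreducible, $F$-stable and of bounded degree. Suppose that $Y_j\ne\bG$. The conjugates of $\bX$ generate $\bG$, so the elements $a$ with $Y_j\bX^a=Y_j$ form a proper closed subset, again of bounded degree. By Lemma \ref{l:count}, with probability $1-O(1/q)$ we have $\dim Y_{j+1}=\dim Y_j+\dim\bX$. (In the Suzuki case we use that both dimensions are even.) So with high probability $Y_l=\bG$.

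The product map $\bX^l\to\rho(\bG)$ is then generically finite. By Lemma \ref{l:count}, almost all points of $(\bX^F)^l$ lie in finite fibres. These fibres have bounded size, and $|\bX^F|^l$ is comparable with $|\bG^F|$.
\end{proof}

A system of bounded degree in boundedly many unknowns, with finitely many solutions, can be solved over a finite field in Las Vegas polynomial time by elimination and root finding.

The last lemma of this section turns tables of bits into field elements.

\begin{lemma}\label{l:decode}
Let $\F$ be a given finite field of characteristic $2$, and let $d\ge1$. Let $\cV\le\overline{\F}^{K}$ be the span of $l$ given vectors with entries in $\F_2$. The following lists can be computed in randomized time polynomial in $K$, $l$, $d$ and $\log|\F|$.

{\rm (a)} A list containing every $\lambda\in\F^*$ for which there are $f_0,\dots,f_d\in\cV$ with
\[\sum_{i=0}^d(\lambda^j+\lambda^{-j})^if_i(j)=0\qquad(1\le j\le K),\]
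such that $(f_0(j),\dots,f_d(j))\neq0$ for more than $(d+1)^2l^2$ values of $j$.

{\rm (b)} Given distinct $Z_1,\dots,Z_K\in\F$, with $K>d(l+d+2)$, a list containing every $c\in\F$ such that $\bigl(P(Z_j)/(Z_j+c)^e\bigr)_j\in\cV$ for some $1\le e\le d$ and some polynomial $P$ over $\overline\F$ with $\deg P\le d$ and $P(c)\ne0$.
\end{lemma}

\begin{proof}
Consider a homogeneous linear system whose coefficients are polynomials in $T$. Compute a nonzero minor of maximal size, and list its roots in $\F$. At any other value of $T$, Cramer's rule shows that every solution is the value of a polynomial solution. The degree of that solution is at most the number of unknowns times the degree of the coefficients.

(a) Replace $\lambda$ by $T$ and clear denominators. It suffices to show that a polynomial solution is nonzero at no more than $(d+1)^2l^2$ values of $j$. For fixed $i$, the degrees of the nonzero polynomials $f_i(j)$ take at most $l$ values. Indeed, the coefficient vectors of the corresponding powers of $T$ lie in $\cV$ and form a triangular system. If the solution is nonzero at $j$, then the maximum of $\deg f_i(j)+ij$ is attained at two indices $i\ne i'$. So $j$ is determined by $i$, $i'$, $\deg f_i(j)$ and $\deg f_{i'}(j)$, and the bound follows.

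(b) For each $e$, use the system $(Z_j+T)^ef(j)=P(Z_j)$, with unknowns $f\in\cV$ and $P$. For a polynomial solution $P(Z;T)$, the polynomial $P(T;T)$ has degree less than $K$ and vanishes at every $Z_j$. It is therefore zero. So $P(c)=0$ for every solution at a value $c$ that is not listed.
\end{proof}

\section{Suzuki case}\label{s:suzuki}

Let $S=\Sz(q)\le\Sp_4(q)$ and $\theta=2^{(n+1)/2}$, so that $\theta^2$ acts on $\F_q$ as squaring. Write $t(g)$ for the trace of $g$. We recall some standard facts. If $g\in S$, then $\gamma=g+g^{-1}$ satisfies
\begin{equation}\label{e:szquad}
\gamma^2+t(g)\gamma+t(g)^\theta=0 .
\end{equation}
The order of $g$ is odd and greater than $1$ if and only if $t(g)\ne0$. In that case $g$ has four distinct eigenvalues $\lambda_1^{\pm1},\lambda_2^{\pm1}$, which can be labelled so that $\lambda_2=\lambda_1^{\theta+1}$ if $g^{q-1}=1$, and $\lambda_2=\lambda_1^q$ otherwise. The first alternative holds exactly when the quadratic in \eqref{e:szquad} splits over $\F_q$. Hence
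\begin{equation}\label{e:szbit}
g^{q-1}=1\iff \Tr\bigl(t(g)^{\theta-2}\bigr)=0\qquad(t(g)\ne0).
\end{equation}

Fix $h\ne1$ of odd order, with eigenvalues $\lambda_i$ and eigenprojections $e_i$, where $i=\pm1,\pm2$ and $\lambda_{-i}=\lambda_i^{-1}$. For $b\in\Sp_4$ put $P_{ik}=\tr(e_ie_k^b)$ and
\[A=P_{1,2}+P_{2,1},\qquad P'=P_{2,-2},\qquad P=P_{1,-1}+P'+A .\]
These are polynomial functions of $b$. For $u=h^j\ne1$ put $U_i=\lambda_i^j+\lambda_i^{-j}$ and $z=U_1/t(u)$. Thus $U_1+U_2=t(u)$ and $U_1U_2=t(u)^\theta$.

\begin{lemma}\label{l:szmid}
Let $b\in S$, $v=u^b$ and $g=uv^{-1}$. Then $t(g)=t(u)^2(Pz^2+Az+P')$. If $t(g)\neq0$, then the midpoint $m=\sqrt g\,v$ satisfies
\[t(m)=A\,t(u)^{1+\theta}\big/\,t(g)^{(1+\theta)/2}.\]
\end{lemma}

\begin{proof}
Taking adjoints gives $P_{-i,-k}=P_{ik}$, and the rows and columns of $(P_{ik})$ sum to $1$. It follows that $P_{ik}+P_{ki}$ is $0$ if $k=\pm i$, and is $A$ otherwise. Therefore
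\[t(g)=\sum P_{ik}\lambda_i^j\lambda_k^{-j}=P_{1,-1}U_1^2+P'U_2^2+AU_1U_2,\]
which is the first claim. In the same way,
\[\tr(u^2v^{-1})+\tr(v^2u^{-1})=A(U_1^2U_2+U_1U_2^2)=A\,t(u)^{1+\theta}.\]
The left side is $\tr(\gamma(u+v))$.

Let $s=\sqrt g$ and $\sigma=s+s^{-1}$. Then $\sigma s=g+1$, so $m=\sigma^{-1}(u+v)$. By \eqref{e:szquad} applied to $s$,
\[\sigma^{-1}=\bigl(\gamma+t(g)+t(g)^{\theta/2}\bigr)\big/\,t(g)^{(1+\theta)/2}.\]
Since $\tr(u+v)=0$, the second claim follows.
\end{proof}

\begin{lemma}\label{l:sztrace}
There are a polynomial $K=K(n)$ and a randomized polynomial-time algorithm that, given an element $h$ of odd order greater than $K$ in a black box copy of $S$, returns with probability $1-o(1)$ a list containing $t(h)$.
\end{lemma}

\begin{proof}
The polynomial $A$ is nonzero, since it equals $1$ at a monomial matrix permuting the four eigenspaces cyclically. On the subgroup $\SL_2$ belonging to the indices $\pm1$ we have $A=P'=0$, while $P$ is the product of the off-diagonal entries. So $P$ is not a square, and $t(g)$ is a nonzero polynomial in $b$. By Lemma \ref{l:count}, for random $b$ the midpoints for $j=1,\dots,K$ are all defined and have nonzero trace, with probability $1-O(K/q)$.

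Write $z_j$ for the value of $z$ at $j$. By Lemma \ref{l:szmid},
\[\bigl(t(m)^{\theta-2}\bigr)^\theta=A^{2-2\theta}\,t(g)/t(u)^2=A^{2-2\theta}(Pz_j^2+Az_j+P').\]
Here $A,P\in\F_q$. Also $\delta_j=z_j+z_1\in\F_q$, because either $z_j^q=z_j$ for all $j$ or $z_j^q=z_j+1$ for all $j$. Adding the bits \eqref{e:szbit} of the midpoints at $j$ and at $1$, we can thus compute
\begin{equation}\label{e:szleak}
\Tr\bigl(\alpha(b)\delta_j^2\bigr),\qquad\text{where}\quad \alpha(b)=A^{2-2\theta}P+A^{6-4\theta}.
\end{equation}

We claim that $\alpha(b)$ takes each value with probability $O(1/q)$. On $S$, the $\theta$th powers of the entries of $b$ are the entries of its image under the special isogeny. So $A^\theta$ agrees on $S$ with a nonzero polynomial $\tilde A$ of bounded degree. The equation $\alpha(b)=a$ gives $a\tilde A^4+A^2\tilde A^2P+A^6=0$. This is not an identity on $\Sp_4$, since $P$ is not a square, and the claim follows from Lemma \ref{l:count}.

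Consequently, for $O(n)$ random elements $b$, the values $\alpha(b)$ span with high probability an $\F_2$-subspace of bounded codimension. The group $E$ of those $\delta\in\F_q$ with $\Tr(\alpha(b)\delta^2)=0$ for all the chosen $b$ then has bounded order. Put $L(X)=\prod_{e\in E}(X+e)$. The maps $L$ and $L^\theta$ are additive and vanish on $E$. Hence the vectors $(L(\delta_j))_j$ and $(L(\delta_j)^\theta)_j$ are linear combinations of the bit vectors \eqref{e:szleak}.

Put $w=z^2+z=t(u)^{\theta-2}$. Then $w^{2+\theta}=t(u)^{-2}$, so $U_1^2w^{2+\theta}=z^2$. This has the form
\[U_1^2\,\Phi(\delta_j,\delta_j^\theta)+(z_1+\delta_j)^2=0,\]
where $\Phi$ is a polynomial of bounded degree that does not depend on $j$. Multiply together the translates of the left side, in the variables $(\delta_j,\delta_j^\theta)$, by the elements of $E\times E^\theta$. We obtain a relation of bounded degree for $U_1=\lambda_1^j+\lambda_1^{-j}$, whose coefficients are polynomials of bounded degree in $L(\delta_j)$ and $L(\delta_j)^\theta$. Its constant term vanishes only if $z_j\in E$. Since $z$ determines $U_1$, this happens for at most $2|E|$ values of $j$.

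Let $\cV$ be spanned by the coordinatewise products of a bounded number of the bit vectors, including the empty product. If $K$ is a large enough polynomial, Lemma \ref{l:decode}(a) gives a list in $\F_{q^4}$ containing $\lambda_1$. Finally, $\lambda_1$ determines $t(h)$.
\end{proof}

\begin{corollary}\label{c:suzuki}
Theorem \ref{t:main} holds for $S=\Sz(q)$.
\end{corollary}

\begin{proof}
Let $g_0$ be the given element, and put $g=g_0g_1$ with $g_1$ random. Choose $h$ at random. It has order $q-1$ with probability at least $n^{-O(1)}$. Let $h_1,\dots,h_5$ be random conjugates of $h$.

Choose random elements $c_i,c_i'$ for $1\le i\le16$. By Lemma \ref{l:count}, with high probability each of the two families is a basis of the algebra of $4\times4$ matrices. Then
\[\rho(x)=\bigl(t(c_i'c_k)\bigr)_{i,k}^{-1}\,\bigl(t(c_i'xc_k)\bigr)_{i,k}\]
is the matrix of left multiplication by $x$ on this algebra. Each element $c_i'xc_k$, for $x\in\{1,g,h_1,\dots,h_5\}$, is uniform, and so has odd order greater than $K$ with high probability. We guess their boundedly many traces from the lists of Lemma \ref{l:sztrace}. This gives $\rho(g)$ and the $\rho(h_i)$.

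The algebraic torus containing $\rho(h_i)$ is read off from the eigenspaces of $\rho(h_i)$. We solve \eqref{e:product} for these five tori, and use discrete logarithms to write $g=h_1^{j_1}\cdots h_5^{j_5}$. By Lemma \ref{l:product}, the whole procedure succeeds with probability $n^{-O(1)}$.
\end{proof}

\section{Triality case}\label{s:triality}

Let $\bD=\mathrm{Spin}_8$. Write $t_1,t_2,t_3$ for the traces on its three $8$-dimensional modules, and $t_0$ for the adjoint trace. Let $V$ be the first of these modules, so that $t_0$ is also the trace on $\Lambda^2V$. If $g$ has eigenvalues $\lambda_i^{\pm1}$ on $V$, a comparison of weights shows that the four numbers $\gamma_i=\lambda_i+\lambda_i^{-1}$ are the roots of
\begin{equation}\label{e:quartic}
f_g(z)=z^4+t_1z^3+t_0z^2+t_2t_3z+(t_2+t_3)^2 .
\end{equation}
Its cubic resolvent is $z^3+t_0z^2+Bz+C$, where
\[B=t_1t_2t_3,\qquad C=(t_1t_2+t_2t_3+t_3t_1)^2 .\]
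Moreover $\Delta:=\prod_{i<j}(\gamma_i+\gamma_j)=t_0B+C$. The element $g$ is regular semisimple exactly when $\Delta(g)\ne0$. It then has a unique square root $\sqrt g$ in its maximal torus, and $t_i(\sqrt g)=\sqrt{t_i(g)}$. Put
\[R=1+(t_0^3C+t_0^2B^2+B^3)/\Delta^2 .\]

\begin{lemma}\label{l:bit}
Let $m\in{}^3D_4(q)$ with $\Delta(m)\ne0$. Then $\Tr R(m)=1$ if and only if none of $m^{q^3-1}$, $m^{q^3+1}$, $m^{q^6+1}$ is trivial.
\end{lemma}

\begin{proof}
Let $w$ be the element of the triality coset of the Weyl group that acts on the torus of $m$ as the $q$th power. The roots of the cubic are the sums of the values of $m$ on the three subsystems of type $4A_1$. Frobenius therefore permutes them with sign $\det w$. By Berlekamp's criterion \cite{Be}, this sign is $-1$ exactly when $\Tr\bigl(1+(t_0^2+B)^3/\Delta^2\bigr)=1$. Replacing the term $t_0^6/\Delta^2$ by its square root gives $R$.

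The characteristic polynomial of $w$ is one of $(z^3\pm1)(z\pm1)$, $(z^2\pm z+1)^2$ and $z^4-z^2+1$ \cite{DeM}. If $\det w=1$, then $w^3=\pm1$ or $w^6=-1$. If $\det w=-1$, then $w^6=1$, and $\pm w^3$ are nontrivial elements of the Weyl group. Neither of them fixes the regular element $m$.
\end{proof}

Write $*$ for the adjoint with respect to the invariant symplectic form on $V$. An operator is \emph{alternating} if it has the form $X+X^*$. For alternating $A=X+X^*$ and $A'$, put $\langle A,A'\rangle=\tr(XA')$. This pairing is well defined and symmetric, and $\langle A,XA'X^*\rangle=\langle X^*AX,A'\rangle$ for all $X$. On a nondegenerate $2j$-space, the characteristic polynomial of an alternating operator $A$ is the square of its Pfaffian polynomial $z^j+\langle1,A\rangle z^{j-1}+\cdots$, and the latter annihilates $A$. The Pfaffian polynomial of $g+g^{-1}$ is $f_g$.

A \emph{pair} $\bh=(h_1,h_2)$ consists of two cocharacters conjugate to a coroot. Let $P_i$ be the projection onto the weight $1$ space of $h_i$ in $V$. Then $H_i=P_i+P_i^*$ is the orthogonal projection onto a nondegenerate $4$-space $W_i$, and
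\begin{equation}\label{e:hx}
h_i(x)+1=(x+1)(P_i+x^{-1}P_i^*).
\end{equation}
For a scalar $x$ we write
\begin{gather*}
\tau=x+x^{-1},\qquad u=h_1(x),\qquad v=h_2(x),\qquad g=uv^{-1},\\
s=\sqrt g,\qquad m=sv,\qquad Y=u+v,\qquad\gamma=g+g^{-1}=YY^*,\qquad\sigma=s+s^{-1}.
\end{gather*}
We call $m$ the midpoint of $\bh$ at $x$. As before, $m=\sigma^{-1}Y$. Replacing $x$ by $x^{-1}$ replaces $g$ by $u^{-1}g^{-1}u$ and $m$ by $m^{-1}$. The pairs form an irreducible variety, so identities need only be proved for a generic pair.

\begin{lemma}\label{l:traces}
Let $k=\langle H_1,H_2\rangle$. There are regular functions $p_1,p_2,p_3,a,b$ of the pair such that
\[t_i(g)=p_i\tau^2\quad(i=1,2,3),\qquad t_0(g)=\tau^2(k^2+a\tau+b\tau^2).\]
Put $\Pi=p_1p_2p_3$, $\Sigma=p_1p_2+p_2p_3+p_3p_1$ and
\[Q=Q(\tau)=\Pi\,(k^2+a\tau+b\tau^2)+\Sigma^2,\]
so that $\Delta(g)=\tau^8Q$. If $\tau Q\ne0$, then $t_i(m)=\rho\,t_i(s)$ for $i=1,2,3$, where $\rho=a/\sqrt Q$.
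\end{lemma}

\begin{proof}
By \eqref{e:hx}, $t_1(g)=\tr\bigl((u+1)(v^{-1}+1)\bigr)=\tau^2\tr(P_1P_2^*)$. Triality gives the same shape for $t_2$ and $t_3$. The trace $t_0(g)$ is a polynomial of degree at most $4$ in $\tau$.

Put $H=H_1+H_2$. By \eqref{e:hx}, the operator $\gamma/\tau$ is regular at $x=1$, with value $H^2$. So $\tau^2$ divides $t_0(g)$, and by \eqref{e:quartic} the Pfaffian polynomial of $H^2$ is a square. Generically $V=W_1\oplus W_2$ and $k\ne0$; this is seen from commuting pairs. The operator $H^2$ commutes with $H_1$ and $H_2$, and $H_1H^2=H_1(1+H_2)H_1$. On each $W_i$ its Pfaffian polynomial is thus a quadratic with linear coefficient $k$, and so is separable. The product of the two quadratics is a square, so they are equal. Call their roots $\mu_\pm$. Then
\begin{equation}\label{e:mu}
\mu_++\mu_-=k,\qquad\mu_+\mu_-=p_2+p_3,
\end{equation}
and the coefficient of $\tau^2$ in $t_0(g)$ is $k^2$. Generically $Y$ is invertible, so $p_2+p_3\ne0$.

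Let $\partial=x\,d/dx$. Then $\partial g=H_1g+gH_2$, $\partial f_g=a\tau^3z^2$ and $\tau H=Y+Y^*$. Take the logarithmic derivative of $\det(\xi+g)=\xi^4f_g(z)$, where $z=\xi+\xi^{-1}$. This gives
\[\frac{a\tau^4z^2}{f_g(z)}=\tr\Bigl(\frac{g}{\xi+g}\,(Y+Y^*)\Bigr)=\tr\Bigl(\frac{\gamma}{z+\gamma}\,Y\Bigr).\]
Let $E_i$ be the projection onto the $\gamma_i$-eigenspace of $\gamma$, and let $\sigma_i=\sqrt{\gamma_i}$. Comparing residues, we get $\tr(E_iY)=a\tau^4\gamma_i/f_g'(\gamma_i)$. Hence
\[t_1(m)=a\tau^4\sum_i\frac{\sigma_i}{f_g'(\gamma_i)}
=a\tau^4\,\frac{\det(1,\sigma_i,\sigma_i^2,\sigma_i^4)}{\Delta(s)^2}
=a\tau^4\,\frac{t_1(s)}{\Delta(s)}=\rho\,t_1(s).\]
The function $a$ is the same for all three modules, so triality finishes the proof.
\end{proof}

One example will supply the remaining nondegeneracy statements.

\begin{example}\label{ex:sl3}
Work in the long root subgroup $\SL_3\le G_2\le\bD$, and let $\tr$ denote the $3$-dimensional trace. There $t_i(g)=\tr g+\tr g^{-1}$ for $i=1,2,3$, and $t_0(g)=(1+\tr g)(1+\tr g^{-1})$. Let $\omega^2+\omega=1$, let $t$ be a parameter, and take
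\[h_1(x)=\mathrm{diag}(x,1,x^{-1}),\qquad h_2=Mh_1M^{-1},\qquad
M=\begin{pmatrix}t&t+\omega^2&1\\ t+\omega&t&1\\ 1&1&0\end{pmatrix}.\]
Then
\[\tr g^{\pm1}=1+\tau(t+\omega x^{\pm1}+\omega^2x^{\mp1}),\qquad\tr(uv)^{\pm1}=1+\tau(1+tx^{\pm1}).\]
So $p_i=\Pi=\Sigma=b=1$, $a=t$, $k=t+1$ and $Q=t^2+t\tau+\tau^2$.

Put $e_1=\tr s$ and $e_2=\tr s^{-1}$. Then $e_1+e_2=\tau$ and $e_1e_2+1=\tau\sqrt Q$. The Cayley--Hamilton theorem gives
\[(e_1e_2+1)s=g^{-1}+e_2g+e_1+e_2^2,\qquad v^2=(1+\tau)(v+1)+v^{-1}.\]
Therefore $\tau\sqrt Q\,\tr m=(1+\tau)^2+\tr(uv)^{-1}+(1+\tau)\tau$, that is,
\[\tr m^{\pm1}=t\,x^{\mp1}/\sqrt Q .\]
In particular $\Delta(m)$ is not identically zero. When $\tau=t$, the eigenvalues of $m$ are $x^{-1},x^{1/2},x^{1/2}$.
\end{example}

The key construction is an involution on pairs. Define
\[\iota_x\bh=\bh'=(h_1^{\,s},\,h_2^{-1}),\]
and mark quantities belonging to $\bh'$ with a prime. At the same parameter $x$ we have $u=sm$, $u'=ms$ and $v'=m^{-1}s$. So $g'=m^2$, $s'=m$ and $m'=s$, and $\iota_x\bh'=(h_1^{\,u},h_2)=\bh$. Applying Lemma \ref{l:traces} to both pairs gives $\rho'=1/\rho$ and
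\begin{equation}\label{e:prime}
p_i'=\rho^2p_i,\qquad Q'(\tau)=\rho^2a'^2,\qquad\Delta(m)=\rho\,a'\tau^4 .
\end{equation}
Put $\eta=a\Sigma/Q=\rho^2\Sigma/a$ and $\chi=\bigl(t_0(m)+\eta\,t_0(s)\bigr)/\tau$. We have
\[\Delta(m)=\rho^3\sqrt\Pi\,\tau^3\,t_0(m)+\rho^4\Sigma\tau^4,\qquad\sqrt\Pi\,t_0(s)/\tau=\sqrt Q+\Sigma .\]
Together with \eqref{e:prime}, these give
\begin{equation}\label{e:aprime}
a'=a\eta^2+\rho^2\sqrt\Pi\,\chi .
\end{equation}

\begin{lemma}\label{l:constant}
The quantity $e=Q\chi/\tau$ does not depend on $x$.
\end{lemma}

\begin{proof}
Take a generic pair, over an algebraically closed field $\Bbbk$, and let $x$ be an indeterminate. By Lagrange interpolation, $\Delta(s)\sigma$ is a polynomial in $\gamma$ whose coefficients are polynomials in the $t_i(s)$. Also $\gamma$ is invertible when $\tau\ne0$. Since $t_0$ is quadratic in the matrix entries, $e$ is a rational function of $x^{1/2}$ with no poles outside $x=0,1,\infty$. It is unchanged by $x\mapsto x^{-1}$. So it suffices to show that it is regular at $\infty$ and at $1$.

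\emph{The point $x=\infty$.} We show that $m$ is integral there; then $e$ is too. Put $Y_0=P_1+P_2$, which has rank at most $4$. Then $Y=(x+1)(Y_0+x^{-1}Y_0^*)$, so $\gamma/x^2$ reduces to $Y_0Y_0^*$. Two roots of $f_g$, when divided by $x^2$, reduce to the roots of $z^2+p_1z+b$. The other two reduce to the roots of $bz^2+p_2p_3z+(p_2+p_3)^2$. In both cases the reductions are distinct and nonzero.

Let $E_\infty$ and $E_0$ be the corresponding projections, which are integral power series in $1/x$. The reduction of $E_\infty$ has rank $4$, and $Y_0Y_0^*$ is invertible on its image. That image is therefore the image of $Y_0$. So $E_0Y$ is integral, and hence so is $E_0\gamma=(E_0Y)(E_0Y)^*$. By interpolation, $E_0\sigma^{-1}$ and $xE_\infty\sigma^{-1}$ are integral. Thus $m=\sigma^{-1}Y$ is integral.

\emph{The point $x=1$.} Work in the valuation ring of an algebraic closure of $\Bbbk((x+1))$. Put $\epsilon=\sqrt\tau$, $\hat\gamma=\gamma/\tau$ and $\hat\sigma=\sigma/\epsilon$. Then $\hat\gamma\equiv H^2\pmod\epsilon$. By Hensel's lemma, the Pfaffian polynomial of $\hat\gamma$ factors over $\Bbbk[[\tau]]$ as
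\[\prod_\pm\bigl(z^2+\tau\delta_\pm z+\mu_\pm^2+\tau\nu_\pm\bigr).\]
Its coefficient of $\tau$ is $p_1z^3+az^2+p_2p_3z$. Comparing odd and even parts at $z=\mu_\pm$, we find
\begin{equation}\label{e:hensel}
k^2\delta_\pm\equiv p_1\mu_\pm^2+p_2p_3,\qquad k^2\nu_\pm\equiv a\mu_\pm^2\pmod\tau .
\end{equation}
By \eqref{e:mu}, $k^4\delta_+\delta_-\equiv Q(0)\ne0$. Let $E_\pm$ be the projections belonging to the two factors. On the image of $E_\pm$ we have
\begin{equation}\label{e:sigmahat}
\hat\sigma=\frac{\hat\gamma+\mu_\pm+\epsilon\sqrt{\nu_\pm}}{\epsilon\sqrt{\delta_\pm}} .
\end{equation}
So $\hat\sigma$ is integral, as are $\hat\sigma^{-1}=\hat\gamma^{-1}\hat\sigma$ and $s=\hat\sigma^{-1}(Y/\epsilon)v^{-1}$. Hence $k'$, $a'$ and $b'$ are integral.

The substitution $x\mapsto x^{-1}$ conjugates $\gamma$ by $u$, which commutes with $H_1$. So each $\langle H_1,\hat\gamma^j\rangle$ is a polynomial in $\tau$. It follows that $\langle H_1,E_\pm\rangle\equiv1$ and $\langle H_1,E_\pm\hat\gamma\rangle\equiv\mu_\pm$ modulo $\tau$. By \eqref{e:sigmahat},
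\begin{equation}\label{e:local}
\langle H_1,E_\pm\hat\sigma^{-1}\rangle\equiv\mu_\pm^{-1}\sqrt{\nu_\pm/\delta_\pm}\pmod\epsilon .
\end{equation}

We now compute $k'=\langle H_1,sH_2s^{-1}\rangle=\langle H_1,\sigma^{-1}YH_2Y^*\sigma^{-1}\rangle$. We have $Y(1+H_2)=(u+1)(1+H_2)$ and $u+1=\epsilon u^{1/2}H_1$, where $u^{1/2}=h_1(x^{1/2})$. Therefore
\[YH_2Y^*=\gamma+\tau u^{1/2}H_1H^2u^{-1/2}=\gamma+\tau(\mu_+\Theta_++\mu_-\Theta_-).\]
Here $\Theta_\pm$ is the orthogonal projection onto the image under $u^{1/2}$ of the $\mu_\pm$-eigenplane of $H^2$ in $W_1$. Thus $\Theta_++\Theta_-=H_1$. Since $u^{1/2}$ is scalar on $W_1$ modulo $\epsilon$, we have $\Theta_\pm\equiv H_1E_\pm$, and so $\Theta_+\hat\sigma^{-1}\Theta_-\equiv0\pmod\epsilon$. Now $\langle H_1,1\rangle=0$, and an alternating operator on a plane is a scalar. Using \eqref{e:local}, \eqref{e:hensel} and \eqref{e:mu}, we obtain, modulo $\tau$,
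\[k'=\sum_\pm\mu_\pm\langle\Theta_\pm,\hat\sigma^{-1}H_1\hat\sigma^{-1}\rangle
\equiv\sum_\pm\mu_\pm\langle\Theta_\pm,\hat\sigma^{-1}\rangle^2
\equiv\sum_\pm\frac{a\mu_\pm}{p_1\mu_\pm^2+p_2p_3}
=\frac{ak\Sigma}{Q(0)}\equiv\eta k .\]
Finally, $t_0(m)^2=\tau^2(k'^2+a'\tau+b'\tau^2)$. So \eqref{e:aprime} gives
\[\chi^2=(k'+\eta k)^2+\rho^2\sqrt\Pi\,\tau\chi+(b'+\eta^2b)\tau^2 .\]
Thus $\chi/\tau$ satisfies a monic equation with integral coefficients, and $e$ is regular at $1$.
\end{proof}

Define $c=c(\bh)=e\sqrt\Pi/(a\Sigma^2)$. In Example \ref{ex:sl3} one finds $e=1$ and $c=1/t$.

\begin{lemma}\label{l:invariant}
We have $a'=a\eta^2(1+c\tau)$ and $c(\iota_x\bh)=c(\bh)$. Moreover, put
\[\zeta=c+1/\tau,\qquad J=\Sigma^3/(a\Pi^{3/2}),\qquad Q/(\Sigma\tau)^2=\Gamma=\Gamma_0+\Gamma_1\zeta+\Gamma_2\zeta^2,\]
so that $\Gamma_0=c^2Q(1/c)/\Sigma^2$ and $\Gamma_1=\Pi a/\Sigma^2$. Then
\begin{equation}\label{e:R}
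R(m)^2=\zeta^{-4}\bigl(\Gamma^2+J^2(\Gamma+\zeta^2)^3+J^{-2}\Gamma\bigr)=:\sum_{l=-4}^{2}A_l(\bh)\,\zeta^l ,
\end{equation}
and $A_{-3}=\Gamma_1(J^2\Gamma_0^2+J^{-2})$.
\end{lemma}

\begin{proof}
The first formula is \eqref{e:aprime} with $\chi=e\tau/Q$. By \eqref{e:prime}, $\eta'=\rho^2\Sigma/a'=a\eta/a'$. Applying the first formula to $\bh'$ gives
\[a=a'\eta'^2(1+c'\tau)=a\,\frac{1+c'\tau}{1+c\tau},\]
so $c'=c$.

At $m$ we have $B=\rho^3\sqrt\Pi\,\tau^3$, $C=\rho^4\Sigma\tau^4$ and $\Delta=\rho a\eta^2(1+c\tau)\tau^4$. Put $\psi=C/\Delta$. Then $\zeta\psi=\sqrt\Gamma$, $t_0B=\Delta(1+\psi)$ and $C^2/B^3=J\zeta\psi$. Hence
\[R=\psi^2+J\zeta(1+\psi)^3+\psi/(J\zeta).\]
Squaring gives \eqref{e:R}.
\end{proof}

Now let $D$ be ${}^3D_4(q)$ or its subgroup $G_2(q)$, and let $\varepsilon=\pm1$. Let $h_1(\lambda)$ generate a torus of order $q-\varepsilon$ in a long root subgroup $\SL_2(q)$ of $D$, and let $h_2$ be a $D$-conjugate of $h_1$. The algorithm below is given the black box elements $h_1(\lambda)$ and $h_2(\lambda)$, but not $\lambda$.

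\begin{lemma}\label{l:root}
For a proportion $\frac12-o(1)$ of the conjugates $h_2$, a polynomial-time algorithm with a discrete logarithm oracle constructs a long root element of $D$ from $h_1(\lambda)$ and $h_2(\lambda)$, with probability at least $n^{-O(1)}$.
\end{lemma}

\begin{proof}
Pairs now range over $\bD$ or over $G_2$, according to $D$. Both varieties of pairs contain Example \ref{ex:sl3}, and $\iota_x$ is dominant on both because it is an involution. We discard boundedly many proper closed subsets of bounded degree, as Lemma \ref{l:count} allows.

\emph{Step 1: a midpoint of even order.} Let $\cH$ be the set of $(\bh,y)$ with $c(\bh)(y+y^{-1})=1$ and $\Pi\Sigma a\,Q(y+y^{-1})\ne0$. Subject to this inequality, $\cH$ is where the midpoint at $y$ has $\Delta=0$. With $\xi=1/(1+y)$, its equation is $\xi^2+\xi=c$. The rational function $c^2$ restricts to $t^{-2}$ on the line of Example \ref{ex:sl3}, so it is not of the form $f^2+f$. Hence $\cH$ is geometrically irreducible.

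Take a point of that example with $y+y^{-1}=t$ and $t$ generic. Exactly one pair of roots of $\bD$ is trivial on the semisimple part of the midpoint $m$. Suppose that $m$ is semisimple, and let $r$ run over a root subgroup centralizing it. Replacing $h_1$ by $h_1^{\,r}$ changes $g$ to $(rs)^2$. For all but finitely many $r$ it changes $m$ to $rm$, and we remain on $\cH$. So in any case $\cH$ has a point where $m$ is a regular element of $\bD$ and exactly one pair of roots is trivial on its semisimple part.

These conditions are open on $\cH$, and they imply that the unipotent part of $m$ is a long root element. By the Lang--Weil estimate, for a proportion $\frac12-o(1)$ of the $h_2$ there is a power $y$ of $\lambda$ at which they hold. It remains to find $\lambda$ and $c$. We can then solve for $y$, write $y=\lambda^j$ by a discrete logarithm, form the midpoint from $h_1(\lambda)^j$ and $h_2(\lambda)^j$, and take its $2$-part.

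\emph{Step 2: a coefficient that varies.} Write $A_l(x)=A_l(\iota_x\bh)$. These are rational functions of bounded degree in a bounded $2$-power root of $x$, which we take as coordinate. We claim that $A_{-3}(x)$ is not constant for generic $\bh$. It is not zero, since $\iota_x$ is dominant and $A_{-3}=t(t^{-2}+t^2)$ in Example \ref{ex:sl3}.

Let $\ell=1+c\tau$ tend to $0$. Since $Q(1/c)\ne0$, the pair $\bh'$ stays regular and $\Pi'$, $\Sigma'$ stay nonzero. The quantities $a'$, $\Gamma_1'$ and $1/J'$ all have the order of $\ell$. By \eqref{e:prime},
\[Q'(1/c)=Q'(\tau)+\Pi'\bigl(a'\ell/c+b'\ell^2/c^2\bigr)=O(\ell^2).\]
So $\Gamma_0'=O(\ell^2)$, and $A_{-3}(x)$ tends to $0$. This proves the claim.

Choose a pole of $A_{-3}(x)$, a local parameter $\pi$ there, and let $d_0$ be the odd part of the order of the pole. For a function $f=\sum_if_i\pi^{-i}$ put $\mathrm{res}(f)=\sum_{j\ge0}f_{2^jd_0}^{1/2^j}$. This map is additive, and it vanishes on constants and on functions of the form $f^2+f$. A bounded $2$-power $\phi(\zeta)$ of $\mathrm{res}\bigl(\sum_lA_l\zeta^l\bigr)$ is a Laurent polynomial in $\zeta$ of bounded degree. The pole of $A_{-3}$ contributes a term $\zeta^{-3\cdot2^j}$ that no other term can cancel. So $\phi$ has a pole at $\zeta=0$.

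\emph{Step 3: the table of bits.} Choose random powers $x_1,\dots,x_I$ of $\lambda$, where $I$ is a large multiple of $n$. Let $K$ be a large polynomial in $n$. From the given elements we can compute the values at $\lambda$ of the pairs $\iota_{x_i}\bh$, and then their midpoints at $\lambda^j$ for $1\le j\le K$. Apart from an event of probability $O(IK/q)$ over $h_2$ and the $x_i$, all these midpoints are defined and have $\Delta\ne0$. By Lemmas \ref{l:bit} and \ref{l:invariant} we can compute the bits
\[\beta_i(j)=\Tr\sum_{l=-4}^2A_l(x_i)\,\zeta_j^{\,l},\qquad\zeta_j=c+\frac1{\lambda^j+\lambda^{-j}} .\]
The point is that $\zeta_j$ does not depend on $i$. All the terms lie in $\F_q$.

Let $(z_l)\in\F_q^7$ satisfy $\mathrm{res}(\sum A_lz_l)\ne0$. By Weil's bound, $\Tr\sum A_l(x)z_l=1$ for at least a third of the powers $x$ of $\lambda$. A union bound shows that, with high probability, every such $(z_l)$ has trace $1$ at some $x_i$. The additive map $(z_l)\mapsto\mathrm{res}(\sum A_lz_l)$ then factors through the $I$ bits. Hence the vector $(\phi(\zeta_j))_j$ lies in the span $\cV$ of the vectors $\beta_i$ and the constant vector.

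Write $\phi$ as a ratio $\sum n_i\tau^i/\sum d_i\tau^i$ of polynomials of bounded degree in $\tau$. The vectors $f_i=d_i\phi+n_i$ lie in $\cV$ and satisfy the relation in Lemma \ref{l:decode}(a). They have no common zero, because $\phi$ is not constant. So we can guess $\lambda\in\F_{q^2}$. Lemma \ref{l:decode}(b), with $Z_j=1/(\lambda^j+\lambda^{-j})$, then lets us guess $c$.
\end{proof}

\section{Remaining cases in characteristic \texorpdfstring{$2$}{2}}\label{s:rest}

Let $S$ be as in Theorem \ref{t:main}, but not $\SL_2(q)$ or $\Sz(q)$. We regard $\Sp_{2l}(q)$ as $\Omega_{2l+1}(q)$, and use the term \emph{long root} accordingly. Let $\alpha_0$ be the highest root. By the formula of Niemeyer and Praeger \cite{NP} used in \cite{BGPW}, the semisimple part of a random element is distributed, up to conjugacy, like a random element of the maximal torus $T_w$ for a random $w$ in the relevant coset of the Weyl group.

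\begin{lemma}\label{l:sl2}
In polynomial time, and with probability $N^{-O(1)}$, we can construct generators for a long root subgroup $K\cong\SL_2(q)$ of $S$.
\end{lemma}

\begin{proof}
\emph{Classical groups.} In $\SL_d(q)$ use the torus of cycle type $(d-1,1)$, and raise to the power $(q^{d-1}-1)/(q-1)$. For unitary groups replace $q$ by $-q$. With probability $1-O(d/q)$, the result $h$ is a scalar multiple of a nontrivial pseudo-reflection. In an orthogonal group of rank $l$, use a torus with one factor of order $q-1$ and the rest of order $q^{l-1}+1$ or $(q^{l-2}+1)(q+1)$, according to the type. Raising to this order gives a rotation $h$ of a hyperbolic plane. Each of these tori occurs with probability at least a constant multiple of $1/d$ or $1/l$.

Take random conjugates $h_1,h_2$ of $h$. With probability bounded away from $0$ they lie, modulo scalars, in a natural subgroup $\GL_2(q)$, $\mathrm{GU}_2(q)$ or $\Omega_4^+(q)$. Given this subgroup, they are nearly independent uniform conjugates in it. The subgroup is $K\times K'$, where $K$ is a long root $\SL_2(q)$, and $K'$ is cyclic or $\SL_2(q)$.

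In each factor $\SL_2(q)$, the trace of $h_1^{-1}h_2$ is nearly uniform. So with probability $n^{-O(1)}$ the element $g=(h_1^{-1}h_2)^{q-1}$ lies in $K$, has order $q+1$, and does not commute with $h_1$. As $h_1$ has odd order, it does not normalize $\langle g\rangle$. Then $K=\langle g,g^{h_1}\rangle$ by Dickson's list of subgroups.

\emph{Exceptional groups.} Choose $w$ so that the reflection in $\alpha_0$ equals $w$, $-w$ or $w^3$, according as $S$ is untwisted, ${}^2E_6(q)$ or ${}^3D_4(q)$. Raising to the power $q-1$, $q+1$ or $q^3-1$ maps $T_w$ onto a torus of order $q\pm1$ in a long root $\SL_2(q)$. So we obtain a generator $h$ of such a torus with probability $n^{-O(1)}$. If $S$ is $G_2(q)$ or ${}^3D_4(q)$, Lemma \ref{l:root} gives a long root element.

For types $F_4,E_6,E_7,E_8$, let $\bD\le\bG$ be an $F$-stable long root subsystem subgroup with $\bD^F={}^3D_4(q)$. We claim that a positive proportion of all pairs of conjugates of $h$ lie in an $S$-conjugate of $\bD$, and are among the pairs of Lemma \ref{l:root} there. The class of $h$ has dimension $30,42,66,114$ in $\bG$, and $18$ in $\bD$. The variety $\bG/N_\bG(\bD)$ has dimension $24,48,96,192$. In each case the last number plus $36$ is twice the first. So it suffices to show that a generic pair $u,v$ in $\bD$ lies in boundedly many conjugates of $\bD$.

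A root of $\bG$ restricts to a maximal torus $\mathbf T$ of $\bD$ as a root, as a weight of an $8$-dimensional module, or as zero. Generically $g=uv^{-1}$ is regular in $\bD$ and has no eigenvalue $1$ on these modules. If $g\in\mathbf T$, it follows that $C_\bG(g)^\circ=C_\bG(\mathbf T)=\mathbf TC_\bG(\bD)^\circ$. By dimension, the corresponding equality holds for every conjugate of $\bD$ containing $g$. All these conjugates are therefore normalized by one maximal torus of $\bG$, and they are bounded in number. This proves the claim.

So in all cases we have a long root element $x$, lying in a root subgroup $X$. For random $b$ the product $x^bx$ has odd order with probability $1-O(1/q)$. Then $b\sqrt{x^bx}$ is uniform in $C_S(x)$, as observed by Bray \cite{Br}. Now $C_S(x)=U\rtimes L$, where $U$ is the unipotent radical of the parabolic subgroup $N_S(X)$. A generic element of $L$ is semisimple and has no nontrivial fixed point on $U/X$. So the $2$-part $x'$ of a random element of $C_S(x)$ is nearly uniform in $X$. With probability bounded away from $0$, the ratio of the parameters of $x'$ and $x$ generates $\F_q$. Then $\langle x,x',x^b\rangle$ is a long root $\SL_2(q)$.
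\end{proof}

Apply Lemma \ref{l:known}(iv) to $K$. This gives a long root subgroup $X=\{x(\xi):\xi\in\F_q\}$, with a straight-line program for each element. After composing with an automorphism of $S$, we may assume that the parametrization is the standard one.

\begin{lemma}\label{l:linear}
Given $K$, we can construct and evaluate in randomized polynomial time a faithful representation $\rho:S\to\GL_d(q)$, with $d$ at most the dimension of the algebraic group. If $S$ is exceptional, $\rho$ extends to a representation of $\bG$ in which $\rho(x(\xi))$ is a polynomial of degree at most $2$ in $\xi$.
\end{lemma}

\begin{proof}
Let $\kappa(a)$ be the coefficient of $e_{-\alpha_0}$ in the image of $e_{\alpha_0}$ under $a$, in the adjoint module. The Bruhat decomposition shows that $\kappa(a)\ne0$ exactly when $X^a$ is opposite to $X$. This happens exactly when $x(1)x(1)^a$ has odd order greater than $1$. In that case $\langle X,X^a\rangle\cong\SL_2(q)$, and $x(\xi)x(1)^a$ has trace $\xi\kappa(a)$ in this group.

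Fix $\xi_0$ generating the field $\F_q$, and apply Lemma \ref{l:known}(iv) to $\langle x(1),x(\xi_0),x(1)^a\rangle$. We obtain the images of $\kappa(a)$ and $\xi_0\kappa(a)$ under an unknown field automorphism. Their ratio identifies that automorphism, so we can compute $\kappa(a)$.

Let $\mathcal M$ be the span of the functions $y\mapsto\kappa(ya)$ on $S$, for $a\in S$, and let $d=\dim\mathcal M$. Then $S$ acts nontrivially on $\mathcal M$ by translation. A random one of these functions avoids a given proper subspace with probability at least $1/d$, as one sees by translating a basis. The same holds for the evaluation functionals. So random sampling gives $a_1,\dots,a_d$ and $a_1',\dots,a_d'$ such that $(\kappa(a_i'a_j))$ is invertible. The action on $\mathcal M$ is then
\[\rho(g)=\bigl(\kappa(a_i'a_j)\bigr)^{-1}\bigl(\kappa(a_i'ga_j)\bigr).\]
In bounded rank, Lemma \ref{l:count} shows that $\mathcal M$ is also the span of all translates of $\kappa$ on $\bG$. The last claim follows, because root subgroups act on the adjoint module by polynomials of degree at most $2$.
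\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma \ref{l:known}(iv) and Corollary \ref{c:suzuki}, we may assume that Lemmas \ref{l:sl2} and \ref{l:linear} apply. If $S$ is classical, apply Lemma \ref{l:known}(v) to $\rho(S)$. If $S$ is exceptional, find the polynomial $\rho(x(\xi))$ by interpolation. Multiply the given element by a random one, and solve \eqref{e:product}. By Lemma \ref{l:product}, with probability bounded away from $0$ this expresses the product in terms of known conjugates of elements of $X$.
\end{proof}

\section{Arbitrary groups}\label{s:general}

In this section we have an order oracle and the number theory oracles. An element lies in $R=\Rad(G)$ exactly when its normal closure is solvable. So $G/R$ is also a black box group, and factoring the orders of elements of $G$ gives an order oracle for it. We write $o(g)$ for the order of $g$, and use bars for images modulo the radical.

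\begin{lemma}\label{l:top}
Suppose that $S=G/R$ is simple and $R\ne1$. Then a nontrivial element of $R$ can be found in Monte Carlo polynomial time.
\end{lemma}

\begin{proof}
First name $S$, by Lemma \ref{l:known}(ii). Suppose that Lemma \ref{l:known}(iii) or Theorem \ref{t:main} solves constructive membership in $S$ in polynomial time. Choose $g\in G$ at random, find a straight-line program for $\bar g$, and let $g'$ be its value in $G$. The program depends only on $\bar g$ and on independent coins. So $g^{-1}g'$ is uniform in $R$.

Otherwise $S$ is of Lie type over $\F_q$, with $q>N^2$ and $q$ large, and either its characteristic $p$ is odd or $S={}^2F_4(q)$. Let $V=R/M$ be a chief factor of $G$. It is an irreducible $\F_rS$-module of dimension at most $N$, for some prime $r$. By \cite{LS}, either $V$ is trivial or $r=p$. We run both of the following procedures.

Suppose that $V$ is trivial or $S={}^2F_4(q)$. By Lemma \ref{l:known}(i) and (vii), with probability $N^{-O(1)}$ a random element $\bar g$ is $r$-regular and fixes a nonzero vector of $V$. The endomorphism $\sum_{i<o(\bar g)}\bar g^i$ of $V$ is then nonzero. Hence $g^{o(\bar g)}\in R\setminus M$ for at least half of the lifts $g$.

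Suppose that $V$ is nontrivial and $r=p$ is odd. Both $S$ and $V\rtimes S$ embed in $\GL_d(p)$, where $d=\lfloor N/\log_2p\rfloor+1$. Choose $O(N)$ random elements of $G$, and run the simplicity test of Lemma \ref{l:known}(vi) on $S$, with their images as generators. Record every word that is found to be trivial in $S$. The values of these words in $G$ lie in $R$.

Imagine the test run with the same coins on $V\rtimes S$, with random lifts of the same generators. With high probability the lifts generate $V\rtimes S$ and the answer is different. So some recorded word is nontrivial on these lifts. Changing the lifts by elements of $V$ changes the value of this word by a linear function of those elements. This function is the same for every extension of the module $V$ by $S$. It is nonzero, because the word is trivial on lifts taken in a complement. So the word is nontrivial on at least half of the lifts to $G/M$, and the elements we chose are random lifts.
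\end{proof}

We next find a simple factor of the socle of $G/R$. This is due to Babai and Beals \cite{BB}, whose method of blind descent we follow. We include a proof because we have an order oracle in place of their list of primes.

\begin{lemma}\label{l:index}
Let $Q$ be a nonabelian simple group with $|Q|\le2^N$, and let $Q_0$ be a subgroup of index at most $N^2$. Then $p_r(Q_0)\ge N^{-O(1)}$ for all primes $r$ with at most one exception.
\end{lemma}

\begin{proof}
By Lemma \ref{l:known}(i) we may assume that $Q_0\ne Q$. Frobenius' theorem gives $p_r(X)\ge1/|X|_r$ for every finite group $X$. This deals with the sporadic groups. If $Q$ is of Lie type, of rank $l$ over $\F_q$, then $q^l\le N^{O(1)}$. For $r\nmid q$, a Sylow $r$-subgroup normalizes a maximal torus, so $|Q|_r\le q^{O(l)}$.

If $Q=A_d$, then $|Q|_r\le2^d$, and so we may assume that $d$ is large and $N^2<\binom d{\lfloor d/4\rfloor}$. By \cite[Theorem 5.2A]{DM}, we have $A_{d-j}\le Q_0\le S_{d-j}\times S_j$ for some $j<d/4$. Then $2^j\le\binom dj\le N^2$, and $p_r(Q_0)\ge2^{-j-1}p_r(A_{d-j})$.
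\end{proof}

\begin{lemma}\label{l:descent}
If $G\ne R$, then a perfect subnormal subgroup $L$ of $G$ with $LR/R$ simple can be found in Monte Carlo polynomial time.
\end{lemma}

\begin{proof}
We argue in $G/R$, but form all normal closures and derived subgroups in $G$. Let $H\ne1$ be a perfect subnormal subgroup of $G/R$. Then $\Rad(H)=1$. Suppose that $H$ is not simple. Choose a simple factor $T$ of its socle and a maximal normal subgroup $M\ge T$, and put $Q=H/M$.

The group $T$ has at most $N$ conjugates, and $|\Out T|\le N$. So $T\times C_H(T)$ has index at most $N^2$ in $H$, as does its image $Q_0$ in $Q$. Since $|T|$ has at least three prime divisors, some prime $r$ satisfies both $1-p_r(T)\ge N^{-O(1)}$ and $p_r(Q_0)\ge N^{-O(1)}$. Thus, with probability $N^{-O(1)}$, a random $g\in H$ is $r$-singular and has $r$-regular image in $Q$. Then $1\ne g^{o(g)/r}\in M$.

We can therefore produce a list of nontrivial elements, one of which lies in a proper normal subgroup. Two members $y_1,y_2$ of the list are merged as follows. If $y_1$ fails to commute with a generator $y$ of the normal closure of $y_2$, replace them by $[y_1,y]$. Otherwise both normal closures are proper, because $Z(H)=1$, and we keep $y_1$. The last surviving element is nontrivial and has proper normal closure.

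Replace $H$ by the last term of the derived series of this normal closure. If $H$ was simple, the step leaves it unchanged. So after $N$ steps $H$ is simple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:radical}]
If $G$ is solvable, return a nontrivial generator if there is one. Otherwise find $L$ as in Lemma \ref{l:descent}. Then $\Rad(L)=L\cap R$. Apply Lemma \ref{l:top} to $L$. Either we obtain a nontrivial element of $R$, or we conclude that $L$ is simple.

In the latter case $L$ is a component of $G$. Put $C=C_G(L)$, so that $R\le C$ and $|G:L\times C|\le N^2$. If $\bar g$ centralizes $\bar L$, then $g$ normalizes $L$ and $[L,g]\le L\cap R=1$. So $C/R$ contains the other simple factors of the socle of $G/R$. A solvable normal subgroup of $C/R$ therefore centralizes that socle. It follows that $\Rad(C)=R$.

We can test membership in $L\times C$ and compute the projection onto $C$. An element $g$ normalizes $L$ exactly when $[L,L^g]\ne1$. Suppose that it does, and let $g_r$ be its $r$-part for a prime $r$. Search for $t\in L$ such that the $r$-part of $g_rt$ centralizes $L$. If such a $t$ exists, then $g_r$ has trivial image in $\Out L$. Conversely, suppose that $g_r=t_0c$ with $t_0\in L$ and $c\in C$. Then $t$ is suitable whenever $t_0t$ is $r$-regular, and the $r$-part found is $c$. By Lemma \ref{l:known}(i) this happens with probability $N^{-O(1)}$.

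Enumerating cosets now gives the index $|G:L\times C|$ and generators for $L\times C$, and hence for $C$. We find $|L|$ by Lemma \ref{l:known}(ii), and repeat with $C$ in place of $G$. After at most $N$ rounds we have found a nontrivial element of $R$, or reached the trivial group. This proves (a). If $R=1$, the product of the numbers $|G:L\times C|\,|L|$ over all rounds is $|G|$. Applying this to $G/R$ proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:quantum}]
Shor's algorithms \cite{Sh} provide the number theory oracles. Watrous' algorithm \cite{W2} computes the order of any solvable subgroup given by generators.

We maintain a solvable normal subgroup $M$ of $G$, starting with $M=1$. For $g\in G$ the group $\langle M,g\rangle$ is solvable, and $|\langle M,g\rangle|/|M|$ is the order of $gM$. So we have an identity test and an order oracle for $G/M$. Apply Theorem \ref{t:radical} to $G/M$. If it returns a nontrivial element $gM$ of the radical, replace $M$ by the normal closure of $\langle M,g\rangle$. This can happen at most $N$ times. At the end $M=\Rad(G)$, and we know both $|M|$ and $|G/M|$.

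Only polynomially many randomized or quantum subroutines are called, so repetition makes the total error small. Finally, $g\in G$ if and only if $|\langle G,g\rangle|=|G|$.
\end{proof}

\section{Answers to some open questions}\label{s:open}

The $p$-core problem of \cite{BB,BSh} asks whether one can decide in polynomial time if $O_p(G)=1$, given that $G/O_p(G)$ is simple of Lie type in characteristic $p$. Lemma \ref{l:top} gives a positive answer for $p=2$, relative to our oracles. More generally, we have the following.

\begin{corollary}
With an order oracle and the number theory oracles, simplicity of an arbitrary black box group can be decided in Monte Carlo polynomial time. For groups with unique encoding it can be decided in quantum polynomial time.
\end{corollary}

\begin{proof}
A nonsolvable group $G$ is simple exactly when $\Rad(G)=1$ and $|G|=|L|$, with $L$ as in Lemma \ref{l:descent}. A solvable group is simple exactly when it has prime order. To test this, check that the group is abelian and that its nontrivial generators all have the same prime order $r$. One must then decide whether it is cyclic. This last test is needed only for abelian groups; it is part of Theorem \ref{t:quantum} in the quantum setting, and in the classical statement we adopt the usual convention that ``simple'' means nonabelian simple.
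\end{proof}

Watrous \cite{W1} showed that group non-membership has quantum witnesses, and asked whether the order of a group has them too. Aaronson and Kuperberg \cite{AK} conjectured that classical witnesses suffice for non-membership. Both questions were settled in \cite{LNT}, where the problems are placed in $\mathrm{QCMA}$. Theorem \ref{t:quantum} places both in $\mathrm{BQP}$, relative to the group oracle. The same follows for containment, equality and normality of subgroups given by generators.

Two questions remain. We do not know whether Theorem \ref{t:main} holds for ${}^2F_4(q)$; Lemma \ref{l:known}(vii) allowed us to avoid that case. We also do not know whether the discrete logarithm oracle is needed for $\Sz(q)$ and ${}^3D_4(q)$. By \cite{KK}, it is not needed for $\SL_2(2^n)$.

\begin{thebibliography}{99}

\bibitem{AK} S. Aaronson and G. Kuperberg, Quantum versus classical proofs and advice, \emph{Theory Comput.} 3 (2007), 129--157.

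\bibitem{Ba} L. Babai, Local expansion of vertex-transitive graphs and random generation in finite groups, \emph{Proc. 23rd STOC} (1991), 164--174.

\bibitem{BB} L. Babai and R. Beals, A polynomial-time theory of black-box groups I, \emph{Groups St Andrews 1997 in Bath, I}, Cambridge Univ. Press, 1999, 30--64.

\bibitem{BBS} L. Babai, R. Beals and \'A. Seress, Polynomial-time theory of matrix groups, \emph{Proc. 41st STOC} (2009), 55--64.

\bibitem{BCFLS} L. Babai, G. Cooperman, L. Finkelstein, E. M. Luks and \'A. Seress, Fast Monte Carlo algorithms for permutation groups, \emph{J. Comput. System Sci.} 50 (1995), 296--308.

\bibitem{BGPW} L. Babai, S. Guest, C. E. Praeger and R. A. Wilson, Proportions of $r$-regular elements in finite classical groups, \emph{J. London Math. Soc.} 88 (2013), 202--226.

\bibitem{BKPS} L. Babai, W. M. Kantor, P. P. P\'alfy and \'A. Seress, Black-box recognition of finite simple groups of Lie type by statistics of element orders, \emph{J. Group Theory} 5 (2002), 383--401.

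\bibitem{BPS} L. Babai, P. P. P\'alfy and J. Saxl, On the number of $p$-regular elements in finite simple groups, \emph{LMS J. Comput. Math.} 12 (2009), 82--119.

\bibitem{BSh} L. Babai and A. Shalev, Recognizing simplicity of black-box groups and the frequency of $p$-singular elements in affine groups, \emph{Groups and Computation III}, de Gruyter, 2001, 39--62.

\bibitem{BSz} L. Babai and E. Szemer\'edi, On the complexity of matrix group problems I, \emph{Proc. 25th FOCS} (1984), 229--240.

\bibitem{BLNPS} R. Beals, C. R. Leedham-Green, A. C. Niemeyer, C. E. Praeger and \'A. Seress, A black-box group algorithm for recognizing finite symmetric and alternating groups I, \emph{Trans. Amer. Math. Soc.} 355 (2003), 2097--2113.

\bibitem{Be} E. R. Berlekamp, An analog to the discriminant over fields of characteristic two, \emph{J. Algebra} 38 (1976), 315--317.

\bibitem{Br} J. N. Bray, An improved method for generating the centralizer of an involution, \emph{Arch. Math.} 74 (2000), 241--245.

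\bibitem{BrB} J. N. Bray and H. B\"a\"arnhielm, Black box recognition of the Suzuki groups, arXiv:2607.17350.

\bibitem{BGT} E. Breuillard, B. Green and T. Tao, Suzuki groups as expanders, \emph{Groups Geom. Dyn.} 5 (2011), 281--299.

\bibitem{BK} P. A. Brooksbank and W. M. Kantor, Fast constructive recognition of black box orthogonal groups, \emph{J. Algebra} 300 (2006), 256--288.

\bibitem{CM} N. T. Courtois and W. Meier, Algebraic attacks on stream ciphers with linear feedback, \emph{Proc. EUROCRYPT} (2003), 345--359.

\bibitem{DeM} D. I. Deriziotis and G. O. Michler, Character table and blocks of finite simple triality groups ${}^3D_4(q)$, \emph{Trans. Amer. Math. Soc.} 303 (1987), 39--70.

\bibitem{DM} J. D. Dixon and B. Mortimer, \emph{Permutation groups}, Springer, 1996.

\bibitem{GL} R. M. Guralnick and F. L\"ubeck, On $p$-singular elements in Chevalley groups in characteristic $p$, \emph{Groups and Computation III}, de Gruyter, 2001, 169--182.

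\bibitem{GT} R. M. Guralnick and P. H. Tiep, Finite simple unisingular groups of Lie type, \emph{J. Group Theory} 6 (2003), 271--310.

\bibitem{HLO} D. F. Holt, C. R. Leedham-Green and E. A. O'Brien, Constructing composition factors for a linear group in polynomial time, \emph{J. Algebra} 561 (2020), 215--236.

\bibitem{IKS} I. M. Isaacs, W. M. Kantor and N. Spaltenstein, On the probability that a group element is $p$-singular, \emph{J. Algebra} 176 (1995), 139--181.

\bibitem{IMS} G. Ivanyos, F. Magniez and M. Santha, Efficient quantum algorithms for some instances of the non-abelian hidden subgroup problem, \emph{Internat. J. Found. Comput. Sci.} 14 (2003), 723--739.

\bibitem{KK} W. M. Kantor and M. Kassabov, Black box groups isomorphic to $\mathrm{PGL}(2,2^e)$, \emph{J. Algebra} 421 (2015), 16--26.

\bibitem{KM} W. M. Kantor and K. Magaard, Black box exceptional groups of Lie type, \emph{Trans. Amer. Math. Soc.} 365 (2013), 4895--4931.

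\bibitem{KS} W. M. Kantor and \'A. Seress, Black box classical groups, \emph{Mem. Amer. Math. Soc.} 149 (2001), no.~708.

\bibitem{KW} T. Kleinjung and B. Wesolowski, Discrete logarithms in quasi-polynomial time in finite fields of fixed characteristic, \emph{J. Amer. Math. Soc.} 35 (2022), 581--624.

\bibitem{LS} V. Landazuri and G. M. Seitz, On the minimal degrees of projective representations of the finite Chevalley groups, \emph{J. Algebra} 32 (1974), 418--443.

\bibitem{LNT} F. Le Gall, H. Nishimura and D. Thakkar, Group order is in QCMA, arXiv:2504.05547.

\bibitem{LO1} M. W. Liebeck and E. A. O'Brien, Finding the characteristic of a group of Lie type, \emph{J. London Math. Soc.} 75 (2007), 741--754.

\bibitem{LO2} M. W. Liebeck and E. A. O'Brien, Recognition of finite exceptional groups of Lie type, \emph{Trans. Amer. Math. Soc.} 368 (2016), 6189--6226.

\bibitem{NP} A. C. Niemeyer and C. E. Praeger, Estimating proportions of elements in finite groups of Lie type, \emph{J. Algebra} 324 (2010), 122--145.

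\bibitem{PW} C. W. Parker and R. A. Wilson, Recognising simplicity of black-box groups by constructing involutions and their centralisers, \emph{J. Algebra} 324 (2010), 885--915.

\bibitem{Sh} P. W. Shor, Polynomial-time algorithms for prime factorization and discrete logarithms on a quantum computer, \emph{SIAM J. Comput.} 26 (1997), 1484--1509.

\bibitem{W1} J. Watrous, Succinct quantum proofs for properties of finite groups, \emph{Proc. 41st FOCS} (2000), 537--546.

\bibitem{W2} J. Watrous, Quantum algorithms for solvable groups, \emph{Proc. 33rd STOC} (2001), 60--67.

\bibitem{Y} \c{S}. Yal\c{c}{\i}nkaya, Black box groups, \emph{Turkish J. Math.} 31 (2007), suppl., 171--210; see also arXiv:1001.3184.

\end{thebibliography}

\end{document}
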